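\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\m}{\mathfrak m}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}

\title[Landau--Coulomb flows of electron--ion mixtures]{On global smooth solutions and epochal relaxation for homogeneous Landau--Coulomb flows of electron--ion mixtures}
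\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Cauchy problem for the spatially homogeneous Landau system of electrons and ions with Coulomb interactions, for initial data of any size and a mass ratio below a threshold that depends on this size. The solution is unique, smooth for all times, and bounded in $L^4$ uniformly in time and in the mass ratio. We also prove that it follows the epochal relaxation predicted by Landau and Grad. The electrons become Maxwellian first, the ions become Maxwellian next at a different temperature, and the two temperatures then merge according to the Landau--Spitzer law, with an error bounded for all times by a power of the mass ratio. No symmetry and no closeness to equilibrium are assumed. The main new estimate concerns electrons scattered by infinitely heavy ions, a flow along which the Fisher information can increase. We show that each increase by a fixed factor consumes a fixed amount of entropy. This gives global well-posedness of that equation for every coupling constant, which was known only for couplings that are large relative to the data.
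\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A fully ionized hydrogen plasma is a mixture of two monatomic species, electrons and ions. In the spatially homogeneous kinetic description, each species has its own velocity distribution. This distribution changes through collisions inside the species and through collisions with the other one. Since the particles interact by the Coulomb force, all four collision operators are of Landau type \cite{Landau}.

What separates a mixture from a single gas is the inequality of the masses, which destroys the symmetry between two colliding particles. For the Boltzmann system with cutoff hard potentials, Gamba and Pavi\'c-\v Coli\'c \cite{GPC} solved the Cauchy problem for arbitrary masses. They also observed that their Povzner constant deteriorates, so that more and more moments are needed, as the masses move apart. Two questions lie beyond their theory, and the plasma is the main physical instance of both. Does the Cauchy problem for a mixture remain solvable in smooth functions when the interaction is Coulomb? And what do the solutions do when the masses are very disparate?

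For one species, the first question was answered by Guillen and Silvestre \cite{GS}, who proved that the Fisher information decreases; see \cite{ISV} for the Boltzmann equation. In the Coulomb case their proof uses the symmetry between the colliding particles. For mixtures, Junn\'e, Winter and Yolda\c s \cite{JWY} and Zhu \cite{Zhu} showed that a mass-weighted Fisher information decreases for a smaller range of potentials; see \cite{DH} for the Boltzmann system. Global smooth solutions are obtained in \cite{JWY} for exponents $\gamma\ge-\sqrt8$, while Coulomb forces have $\gamma=-3$. The same work shows that for $\gamma<-\sqrt8$ the Fisher information can increase when one species has infinite mass. It solves this infinite-mass equation globally, in the Coulomb case under the condition that the electron--ion coupling be large relative to the datum, and it leaves finite mass ratios open. Uniqueness of bounded solutions is studied in \cite{Caja}.

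The second question has a classical formal answer. Let $\eps^2$ be the mass ratio. The light species should become Maxwellian in a time of order $1$, the heavy one in a time of order $\eps^{-1}$, and the temperatures should equalize in a time of order $\eps^{-2}$, following an explicit ordinary differential equation. This picture goes back to Landau \cite{Landau} and Spitzer \cite{Spitzer}, and is known as epochal relaxation after Grad \cite{Grad}. Degond and Lucquin-Desreux \cite{DL} derived it by formal expansions, on which asymptotic-preserving schemes are built \cite{GJL}. The rigorous works that we know on small mass ratios with nonlinear collisions address the massless electron limit of spatially inhomogeneous models. They assume regularity of the solutions \cite{BGNS}, or electrons close to a Maxwellian \cite{FG}. We are not aware of a proof of epochal relaxation for the Landau system.

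In this work we answer both questions for disparate masses. Given a bound $N$ on the initial data, we prove that for $\eps\le\eps_0(N)$ the Landau--Coulomb system has a unique global smooth solution, and we describe this solution through the three epochs, uniformly for $t\in[0,\infty)$.

The starting point is the infinite-mass equation, which governs the first epoch. As in \cite{JWY}, we add a spherical Fisher information to the usual one and pay for the errors with entropy dissipation. Our spherical term differs from theirs in two respects. It has the same scaling as the Fisher information $I$, and it is cut off at the radius $I^{-1/2}$, inside which the ions dominate the electron--electron collisions. A Hardy inequality on collision spheres then bounds every error by $I$ times the entropy dissipation, which is integrable in time. No largeness of the coupling is needed.

For $\eps>0$ we do not differentiate the Fisher information at all. We use instead that an $L^4$ bound propagates as long as the solution stays close to a function bounded in $L^3$. This is in the spirit of the critical $L^{3/2}$ theory of Golding, Gualdani and Loher \cite{GGL}. During the initial layer of each species, the nearby function solves a limit equation. Afterwards it is a Maxwellian. Closeness to Maxwellians comes from the entropy dissipation estimates of Desvillettes \cite{Des} and Carrapatoso, Desvillettes and He \cite{CDH}, combined with slowly growing moment bounds as in Toscani and Villani \cite{TV}. The new point in this part is a bound on the ion moments that is uniform in $\eps$. It follows by writing the electron drag as a friction plus a remainder controlled by the entropy dissipation.

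Section \ref{s:main} fixes the notation and states the results, and Section \ref{s:model} collects the identities satisfied by the system. Sections \ref{s:fisher} and \ref{s:LL} treat the infinite-mass equation. Section \ref{s:relax} contains the moment and entropy estimates. Sections \ref{s:exist} and \ref{s:epoch} prove the theorems on the mixture. The local theory and the bounds on the coefficients are in the appendices.

\section{Notation, Preliminaries and Main Results}\label{s:main}

\subsection{Notation and Preliminaries}
For $z\in\R^3\setminus\{0\}$, let $\Pi(z)$ be the orthogonal projection onto $z^\perp$, and set
\[
a(z)=\frac{\Pi(z)}{|z|},\qquad b(z)=\nabla\cdot a(z)=-\frac{2z}{|z|^3},\qquad A[u]=a*u,\qquad B[u]=b*u .
\]
Then $\nabla\cdot B[u]=-8\pi u$. The Landau--Coulomb operator is
\[
Q(u)=\nabla\cdot\big(A[u]\nabla u-B[u]u\big).
\]
Let $\eps^2\le 1$ be the ratio of the electron mass to the ion mass. The electron distribution $f(t,v)$ and the ion distribution $g(t,w)$ are probability densities, and each velocity is measured in the thermal unit of its own species. With $g_\eps=\eps^{-3}g(\cdot/\eps)$, the system reads
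\begin{equation}\label{system}
\left\{\begin{aligned}
\partial_tf&=Q(f)+\nabla_v\cdot\big(A[g_\eps]\nabla f-\eps^2B[g_\eps]f\big),\\
\partial_tg&=\eps Q(g)+\nabla_w\cdot\big(\eps^2A[f](\eps w)\nabla g-\eps B[f](\eps w)g\big).
\end{aligned}\right.
\end{equation}
As $\eps\to0$, both equations formally become cases of the Landau--Lorentz equation
\begin{equation}\label{LL}
\partial_tu=Q(u)+\nu\,\nabla\cdot\big(a(v)\nabla u\big).
\end{equation}
The electrons have $\nu=1$. The ions, in the time variable $\eps t$, have $\nu=0$.

We write $\br v=(1+|v|^2)^{1/2}$, $\B_R=\{|v|<R\}$, and $\|\cdot\|_p$ for the norm of $L^p(\R^3)$. The moments, temperature, entropy, relative entropy and Fisher information are
\begin{gather*}
\m_k(u)=\int u\br v^k,\qquad T[u]=\frac13\int u|v|^2,\qquad H(u)=\int u\log u,\\
H(u|M)=\int u\log\frac uM,\qquad I(u)=\int\frac{|\nabla u|^2}u .
\end{gather*}
The centered Maxwellian is $M_T=(2\pi T)^{-3/2}e^{-|v|^2/2T}$. With $X=\nabla\log u$, and a star denoting evaluation at $v_*$, the entropy dissipation of $Q$ is
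\[
D(u)=\frac12\iint uu_*\,a(v-v_*)(X-X_*)\cdot(X-X_*)\dd v\dd v_* .
\]
We use Pinsker's inequality $\|u-M\|_1^2\le2H(u|M)$ without comment.

\subsubsection{Functional spaces}
Let $\mathcal S$ be the Schwartz space on $\R^3$, and let $\cP_\Lambda$ be the set of probability densities with $\m_2(u)\le\Lambda$ and $H(u)\le\Lambda$. We put
\[
\|u\|_*=\|u\|_4+\m_{50}(u),\qquad
[u]_{\bar t}=\sup_{0\le t\le\bar t}\|u(t)\|_*+\int_0^{\bar t}\|u\|^2_{L^{12}(\B_1)}\dd t .
\]

\begin{definition}
A \emph{strong solution} on $[0,\bar t]$ is a distributional solution $u\in C([0,\bar t];L^2)$, with values in probability densities, such that $[u]_{\bar t}<\infty$ and $\br v^{7/2}\nabla u\in L^2((0,\bar t)\times\R^3)$. It is \emph{global} if this holds for every $\bar t$.
\end{definition}

Fix $k_*=5000$. We denote by $\Omega_N$ the set of pairs $(f_0,g_0)$ of probability densities in $\mathcal S$ such that
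\[
\int wg_0\dd w=0,\qquad I(u)+\|u\|_4+\m_{k_*}(u)\le N\quad\text{for }u=f_0,\,g_0 .
\]
The first condition selects the initial rest frame of the ions. Non-negative Schwartz functions have finite Fisher information \cite{TV}. Hence, in this frame, every pair of Schwartz probability densities lies in some $\Omega_N$.

\subsection{Main Results}

\subsubsection{Fisher information with infinitely heavy ions}
The first result is the basis of the other two.

\begin{theorem}[Landau--Lorentz equation]\label{t:LL}
Let $\nu\ge0$ and let $u_0\in\mathcal S$ be a probability density. Then \eqref{LL} has a unique global strong solution with $u(0)=u_0$. If $\nu>0$, then
\begin{equation}\label{fisher-bound}
I(u(t))\le12\,I(u_0)\exp\big(C_0\,\nu^{-2}H(u_0|M_{T[u_0]})\big)\qquad\text{for all }t\ge0,
\end{equation}
where $C_0$ is an absolute constant.
\end{theorem}

The case $\nu=0$ is essentially due to \cite{GS} and is included for later use. For $\nu>0$, Theorem 1.3 of \cite{JWY} requires $\nu$ to exceed a large constant times a quantity that is at least $2+H(u_0|M_{T[u_0]})$.

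\subsubsection{Existence and uniqueness theory}

\begin{theorem}[Existence and Uniqueness]\label{t:exist}
For every $N$ there are $\eps_0(N)>0$ and $C(N)$ with the following property. If $0<\eps\le\eps_0(N)$ and $(f_0,g_0)\in\Omega_N$, then \eqref{system} has a unique non-negative solution $(f,g)\in C^1([0,\infty);\mathcal S\times\mathcal S)$ with these data, and
\[
\sup_{t\ge0}\big(\|f(t)\|_*+\|g(t)\|_*\big)\le C(N).
\]
\end{theorem}

\subsubsection{Epochal relaxation}
Write $T_e=T[f]$ and $T_i=T[g]$. Let $(\Theta_e,\Theta_i)$ solve the Landau--Spitzer equations
\begin{equation}\label{LS}
\frac{\mathrm d\Theta_i}{\mathrm d\tau}=-\frac{\mathrm d\Theta_e}{\mathrm d\tau}=c_*\frac{\Theta_e-\Theta_i}{\Theta_e^{3/2}},\qquad c_*=\frac43\sqrt{\frac2\pi},
\end{equation}
with initial values $T[f_0]$ and $T[g_0]$. Let $f^0$ solve \eqref{LL} with $\nu=1$ and datum $f_0$, and let $g^0$ solve \eqref{LL} with $\nu=0$ and datum $g_0$. Let $(f_\infty,g_\infty)$ be the equilibrium of \eqref{system} with the momentum and energy of the data, see \eqref{equilibrium}.

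\begin{theorem}[Epochal relaxation]\label{t:epoch}
The solution of Theorem \ref{t:exist} has the following properties, with $C=C(N)$.
\begin{itemize}
\item[(a)] (Separate thermalization) For all $t\ge0$,
\begin{align*}
H\big(f(t)|M_{T_e(t)}\big)&\le C\big((1+t)^{-1/2}+\eps^{2/5}\big),\\
H\big(g(t)|M_{T_i(t)}\big)&\le C\big((1+\eps t)^{-1/2}+\eps^{1/15}\big).
\end{align*}
\item[(b)] (Landau--Spitzer law) For all $t\ge0$,
\[
|T_e(t)-\Theta_e(\eps^2t)|+|T_i(t)-\Theta_i(\eps^2t)|\le C\eps^{1/80}.
\]
\item[(c)] (The three epochs) For fixed data, as $\eps\to0$,
\begin{align*}
\sup_{t\ge0}\big\|f(t)-f^0(t)-M_{\Theta_e(\eps^2t)}+M_{\Theta_e(0)}\big\|_1&\to0,\\
\sup_{t\ge0}\big\|g(t)-g^0(\eps t)-M_{\Theta_i(\eps^2t)}+M_{\Theta_i(0)}\big\|_1&\to0 .
\end{align*}
\item[(d)] (Equilibrium) $H(f(t)|f_\infty)+H(g(t)|g_\infty)\le C\eps^{-2}t^{-24/25}$ for $t\ge1$.
\end{itemize}
\end{theorem}

\begin{remark}
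The threshold $\eps_0$ depends on $N$. Global regularity for all data at one fixed mass ratio is not proved here. The exponents and the number of moments have not been optimized.
\end{remark}

\section{Kinetic Model}\label{s:model}

\subsection{Collision operators}
For two species with equal densities and equal absolute charges, the Landau system in physical velocities is
\[
\partial_tF_i=\sum_{j=1}^2\frac1{m_i}\nabla\cdot\int a(v-v_*)\Big(\frac{F_j(v_*)\nabla F_i(v)}{m_i}-\frac{F_i(v)\nabla F_j(v_*)}{m_j}\Big)\dd v_* .
\]
The choice $m_1=1$, $m_2=\eps^{-2}$, $F_1=f$, $F_2=g_\eps$ gives \eqref{system}. By Proposition \ref{p:local} there is a unique maximal Schwartz solution. It is positive for $t>0$, and it persists as long as $\|f\|_4+\|g\|_4$ stays bounded.

In integrals against $f(v)g(w)$ we write
\[
z=v-\eps w,\qquad\xi=\nabla\log f(v)-\eps\nabla\log g(w).
\]
The cross terms in \eqref{system} are then $\nabla_v\cdot\int fg\,a(z)\xi\dd w$ and $-\eps\nabla_w\cdot\int fg\,a(z)\xi\dd v$.

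\subsection{Weak form}
For a smooth function $\varphi$ whose derivatives grow polynomially,
\begin{align}
\ddt\int f\varphi&=\int Q(f)\varphi+\iint fg\big(a(z):\nabla^2\varphi(v)+(1+\eps^2)b(z)\cdot\nabla\varphi(v)\big),\label{weak-f}\\
\ddt\int g\varphi&=\eps\int Q(g)\varphi+\int g\big(\eps^2A[f](\eps w):\nabla^2\varphi+\eps(1+\eps^2)B[f](\eps w)\cdot\nabla\varphi\big).\label{weak-g}
\end{align}
In particular,
\begin{equation}\label{Ti}
\frac32\frac{\mathrm dT_i}{\mathrm dt}=\eps^2\int g\operatorname{tr}A[f](\eps w)+\eps(1+\eps^2)\int g\,w\cdot B[f](\eps w).
\end{equation}

\subsection{Conservation laws and entropy}
The two masses, the momentum $\eps\int vf+\int wg$ and the energy $T_e+T_i$ are conserved. Set
\[
D_\times=\iint fg\,a(z)\xi\cdot\xi,\qquad D_L=\iint fg\,a(z)\nabla\log f\cdot\nabla\log f,
\]
and $\cD=D(f)+\eps D(g)+D_\times$. Then $\ddt(H(f)+H(g))=-\cD$, and separately
\begin{equation}\label{entropies}
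\begin{aligned}
\ddt H(f)&=-D(f)-D_L+8\pi\eps^2\int f(\eps w)g(w)\dd w,\\
\ddt H(g)&\le-\eps D(g)+8\pi\eps^2\int f(\eps w)g(w)\dd w .
\end{aligned}
\end{equation}
We also recall that
\begin{equation}\label{HMT}
0\le H(u|M_{T[u]})=H(u)+\tfrac32\log(2\pi e\,T[u])=\min_{T>0}H(u|M_T).
\end{equation}
For data in $\Omega_N$ it follows that, with constants depending only on $N$,
\begin{equation}\label{basic}
f(t),g(t)\in\cP_\Lambda,\qquad c\le T_e,T_i\le C,\qquad\Big|\int wg\Big|\le C\eps,\qquad\int\cD\dd t\le C .
\end{equation}

The equilibria of \eqref{system} are the pairs
\begin{equation}\label{equilibrium}
\big(M_T(v-\eps\bar w),\,M_T(w-\bar w)\big),\qquad T>0,\ \bar w\in\R^3 .
\end{equation}
For the equilibrium $(f_\infty,g_\infty)$ with the momentum and energy of the data, $|\bar w|\le C\eps$, and $c\le T\le C$ when $\eps$ is small. It minimizes the total relative entropy of $(f,g)$ among the pairs \eqref{equilibrium}. The minimum
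\[
\cH=H(f|f_\infty)+H(g|g_\infty)
\]
satisfies $\cH\le C$ and $\cH'=-\cD$.

\section{The Fisher information estimate}\label{s:fisher}

For $0<\delta\le\frac12$, fix a smooth function $\rho>0$ on $[0,\infty)$ which is constant near $0$, satisfies $0\le\rho'\le1$, and equals $r$ for $r\ge\delta$. Note that $\rho(r)\ge r$. The matrix
\[
a_\delta(v)=\rho(|v|)^{-3}\big(|v|^2\Id-v\otimes v\big)
\]
is smooth, and equals $a(v)$ for $|v|\ge\delta$. Let $h=h_\delta$ be the maximal solution of
\begin{equation}\label{reg}
\partial_th=Q(h)+\nu\nabla\cdot(a_\delta\nabla h),\qquad h(0)=(1-\delta)u_0+\delta\,\frac{\br v^{-100}}{\int\br v^{-100}} .
\end{equation}
By Proposition \ref{p:local}, on compact time intervals $h$ is comparable to $\br v^{-100}$ and $|\nabla^j\log h|\le C\br v^{11j}$ for $1\le j\le4$. This justifies all integrations by parts below. Since $a_\delta v=0$, the last term of \eqref{reg} preserves every radial moment. In particular $T[h]$ is constant.

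\begin{proposition}\label{p:fisher}
If $\nu=0$, then $I(h)$ is non-increasing. If $\nu>0$, then
\[
I(h(t))\le12\,I(h(0))\exp\Big(C_0\nu^{-2}\big(H(h(0))-H(h(t))\big)\Big),
\]
with an absolute constant $C_0$.
\end{proposition}

In this section all constants are absolute. We write $X=\nabla\log h$, $F=hh_*$, $z=v-v_*$, and
\[
q=z\times(X-X_*),\qquad D=D(h)=\frac12\iint F\frac{|q|^2}{|z|^3},\qquad\cK=\iint F\frac{|\nabla q|^2}{|z|^3},
\]
where $\nabla q$ is the gradient in $(v,v_*)$. Differentiating $q\cdot z=0$ gives $|q|\le|z||\nabla_vq|$.

A \emph{collision sphere} is the set of pairs $v=V+\frac12|z|\sigma$, $v_*=V-\frac12|z|\sigma$, $\sigma\in S^2$, with $V$ and $|z|$ fixed. On such a sphere $F$ is even and $q=2\sigma\times\nabla_\sigma\log F$. Moreover,
\begin{equation}\label{sphere}
\begin{gathered}
|\nabla_\sigma q|^2=4\big(|\nabla_\sigma^2\log F|^2+|\nabla_\sigma\log F|^2\big),\\
|\nabla q|^2=\tfrac12|\nabla_Vq|^2+2|\partial_{|z|}q|^2+2|z|^{-2}|\nabla_\sigma q|^2 .
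\end{gathered}
\end{equation}

The first lemma is the estimate of Guillen and Silvestre, with the dissipation retained.

\begin{lemma}[\cite{GS}]\label{l:GS}
$\langle I'(h),Q(h)\rangle\le-\cK/4$.
\end{lemma}

\begin{proof}
We have $I'(h)=\Psi:=-2\Delta\log h-|X|^2$. The fields $R_k=(e_k\times z)\cdot(\nabla_v-\nabla_{v_*})$ generate rotations of $\R^6$, and $q_k=R_k\log F$. Therefore $R_k(\Psi+\Psi_*)=-2F^{-1}\nabla\cdot(F\nabla q_k)$, and
\[
\langle I'(h),Q(h)\rangle=-\frac12\sum_k\iint\frac{Fq_k}{|z|^3}R_k(\Psi+\Psi_*)
=-\iint\frac F{|z|^3}\Big(|\nabla q|^2-\frac6{|z|}\,q\cdot\partial_{|z|}q\Big).
\]
It is proved in \cite{GS} that every smooth, positive, even $F$ on $S^2$ satisfies
\[
\int_{S^2}F\big(|\nabla^2_\sigma\log F|^2+|\nabla_\sigma\log F|^2\big)\ge\frac{19}4\int_{S^2}F|\nabla_\sigma\log F|^2 .
\]
Hence $6\int_{S^2}F|q|^2\le\frac32\int_{S^2}F|\nabla_\sigma q|^2$. Since $6|z|^{-1}|q||\partial_{|z|}q|\le\frac32|\partial_{|z|}q|^2+6|z|^{-2}|q|^2$, \eqref{sphere} shows that the mixed term contributes at most $\frac34\cK$.
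\end{proof}

We now write $Q(h)=-\nabla\cdot(hU)$, with the velocity field
\[
U(v)=-\int h_*\,a(z)(X-X_*)\dd v_*=\int h_*\frac{z\times q}{|z|^3}\dd v_* .
\]

\begin{lemma}[Hardy inequality for the collisional velocity field]\label{l:hardy}
\[
\int h|\nabla U|^2\le C\,I(h)^{1/2}\,\cK,\qquad\int h\frac{|U|^2}{|v|}\le C\,I(h)^{1/2}(D\cK)^{1/2}.
\]
\end{lemma}

\begin{proof}
Integration by parts gives $\int h_*|z|^{-1}\dd v_*\le\frac12\|\nabla h\|_1\le I(h)^{1/2}$. By Cauchy--Schwarz and $|q|\le|z||\nabla q|$,
\[
|U|^2\le I(h)^{1/2}\int h_*\frac{|q|^2}{|z|^3}\dd v_*,\qquad|\nabla U|^2\le CI(h)^{1/2}\int h_*\frac{|\nabla q|^2}{|z|^3}\dd v_* .
\]
This proves the first inequality. For the second, it suffices to show that on each collision sphere
\begin{equation}\label{hardy-sphere}
\int_{S^2}F\frac{|q|^2}{|v|}\le C\Big(\int_{S^2}F|q|^2\Big)^{1/2}\Big(\int_{S^2}F|\nabla q|^2\Big)^{1/2},
\end{equation}
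and then to multiply by $|z|^{-3}$ and integrate over all spheres.

Let $\sigma_0$ minimize $|v|$ on the sphere. The triangle inequality gives $|v|\ge\frac14|z||\sigma-\sigma_0|$. From $\Delta_\sigma|\sigma-\sigma_0|=|\sigma-\sigma_0|^{-1}-\frac34|\sigma-\sigma_0|$ we obtain, for $\phi\ge0$,
\[
\int_{S^2}\frac\phi{|\sigma-\sigma_0|}\le\int_{S^2}\Big(\frac32\phi+|\nabla_\sigma\phi|\Big).
\]
With $\phi=F|q|^2$, the left side of \eqref{hardy-sphere} is therefore at most
\[
\frac C{|z|}\int_{S^2}F|q|\big(|q|+|q|^2+|\nabla_\sigma q|\big).
\]
For $\lambda=\log F$, integration by parts gives $\int F|\nabla_\sigma\lambda|^4\le4\int F|\nabla_\sigma\lambda|^2|\nabla^2_\sigma\lambda|$. Thus $\int F|q|^4\le C\int F|\nabla_\sigma q|^2$. By \eqref{sphere} we also have $|q|\le|\nabla_\sigma q|\le|z||\nabla q|$. Now \eqref{hardy-sphere} follows from Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:fisher}]
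The case $\nu=0$ is Lemma \ref{l:GS}. Let $\nu>0$ and $r=|v|$. Put $L_k=(e_k\times v)\cdot\nabla$ and $\omega=v\times X$, so that
\[
\omega_k=L_k\log h,\qquad\mathcal Lh:=\nabla\cdot(a_\delta\nabla h)=\rho^{-3}\sum_kL_k^2h .
\]
Differentiating $\omega\cdot v=0$ in the tangential direction $\omega$ gives
\begin{equation}\label{ricci}
|\omega|^2\le\sum_{j,k}|L_j\omega_k|^2\le r^2|\nabla\omega|^2 .
\end{equation}
We set
\[
\cG=\int\rho^{-3}h|\nabla\omega|^2,\qquad D_\delta=\int\rho^{-3}h|\omega|^2,\qquad\text{so that}\quad\ddt H(h)=-D-\nu D_\delta .
\]
Fix a smooth $\chi$ with $1_{[0,1]}\le\chi\le1_{[0,2]}$. For a radius $r_0>0$ to be chosen, define
\[
\theta=\rho^{-2}\chi(r/r_0),\qquad J(h)=\int\theta h|\omega|^2 .
\]
Then $0\le J\le I$, and
\begin{equation}\label{theta}
\theta+r|\theta'|\le C\rho^{-2}1_{r\le2r_0}.
\end{equation}

\subsubsection*{Step 1. (Collisions with the ions)}
We have $J'(h)=-\theta\big(2\sum_jL_j\omega_j+|\omega|^2\big)$. By rotation invariance,
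\[
L_kI'(h)=-\frac2h\nabla\cdot(h\nabla\omega_k),\qquad L_kJ'(h)=-\frac{2\theta}h\sum_jL_j(hL_j\omega_k).
\]
Two integrations by parts give
\begin{align*}
\langle I'(h),\mathcal Lh\rangle&=-2\int h\,\nabla(\rho^{-3}\omega):\nabla\omega\le-\cG+9\int\rho^{-5}h|\omega|^2,\\
\langle J'(h),\mathcal Lh\rangle&=-2\int\rho^{-3}\theta h\sum_{j,k}|L_j\omega_k|^2\le-2\int\rho^{-3}\theta h|\omega|^2 .
\end{align*}
The function $9\rho^{-2}-10\theta$ is negative for $r\le r_0$ and at most $9r_0^{-2}$ elsewhere. Hence
\begin{equation}\label{step1}
\langle(I+5J)'(h),\mathcal Lh\rangle\le-\cG+9r_0^{-2}D_\delta .
\end{equation}

\subsubsection*{Step 2. (Collisions among the electrons)}
Write $J=\int h\,GX\cdot X$ with $G=\theta(r^2\Id-v\otimes v)$, and let $Z=GX=\theta\,\omega\times v$. In the direction $-\nabla\cdot(hU)$, the variation of $\log h$ is $-U\cdot X-\nabla\cdot U$. With summation over repeated indices,
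\begin{align*}
\langle J'(h),Q(h)\rangle&=\int hU\cdot\nabla(GX\cdot X)-2\int hZ\cdot\nabla(U\cdot X+\nabla\cdot U)\\
&=\int h\,(U\cdot\nabla G)X\cdot X+2\int h\,\partial_jZ_k\,\partial_kU_j .
\end{align*}
Here $(U\cdot\nabla G)X\cdot X=X\cdot Y$, where $Y=(U\cdot\nabla\theta)\,\omega\times v+2\theta\,\omega\times U$. Since $hX=\nabla h$,
\[
\langle J'(h),Q(h)\rangle=\int h\big(2\,\partial_jZ_k\,\partial_kU_j-\nabla\cdot Y\big).
\]
The second derivatives of $\theta$ enter only through $\nabla^2\theta\,(\omega\times v)=r^{-1}\theta'\,\omega\times v$. By \eqref{ricci} and \eqref{theta}, the integrand is thus bounded by $Ch\rho^{-2}1_{r\le2r_0}|\nabla\omega|(|U|+r|\nabla U|)$. Using $\rho\ge r$ and Lemma \ref{l:hardy}, we get
\begin{equation}\label{step2}
\begin{aligned}
5|\langle J'(h),Q(h)\rangle|&\le C\cG^{1/2}\Big(\int h\frac{|U|^2}r+r_0\int h|\nabla U|^2\Big)^{1/2}\\
&\le\nu\cG+C_1\nu^{-1}I(h)^{1/2}\big((D\cK)^{1/2}+r_0\cK\big).
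\end{aligned}
\end{equation}

\subsubsection*{Step 3. (Growth consumes entropy)}
Consider a time interval on which $I(h)\le\bar I$, and choose $r_0=\nu/(8C_1\bar I^{1/2})$. The right side of \eqref{step2} is then at most $\nu\cG+\frac14\cK+C\nu^{-2}\bar ID$. With Lemma \ref{l:GS} and \eqref{step1},
\begin{equation}\label{step3}
\ddt(I+5J)\le C_2\nu^{-2}\bar I\,(D+\nu D_\delta)=-C_2\nu^{-2}\bar I\,\ddt H(h).
\end{equation}
Let $t_n$ be the first time at which $I(h)=12^nI(h(0))$, if there is one. Apply \eqref{step3} on $[t_{n-1},t_n]$ with $\bar I=12^nI(h(0))$. Because $I\le I+5J\le6I$, the functional $I+5J$ increases on this interval by at least $\bar I/2$. So the entropy drops by at least $\nu^2/(2C_2)$. Consequently $t_n\le t$ implies $n\le2C_2\nu^{-2}(H(h(0))-H(h(t)))$. The claim follows with $C_0=2C_2\log12$.
\end{proof}

\section{Proof of Theorem \ref{t:LL} (Landau--Lorentz equation)}\label{s:LL}

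The lemmas of this section will also be applied to each equation of \eqref{system}. We therefore state them for
\begin{equation}\label{general}
\partial_tu=Q(u)+\nabla\cdot(\cA\nabla u-\cB u),
\end{equation}
where $\cA(t,v)$ is a symmetric non-negative matrix and $\cB(t,v)$ is a vector. In the first two lemmas, $u$ has the smoothness and decay given by Proposition \ref{p:local}. The first is a variant of the moment estimate in \cite{CDH}.

\begin{lemma}[Moments of the collision operator]\label{l:mom}
For $k\ge6$ and $u\in\cP_\Lambda$ with $\m_k(u)<\infty$,
\[
\int Q(u)\br v^k\le-c\,\m_{k-3}(u)+C+C\,D(u)\,\m_k(u),
\]
where $c,C>0$ depend on $k$ and $\Lambda$.
\end{lemma}

\begin{proof}
Let $\varphi=\br v^k$ and $z=v-v_*$. We split
\[
\int Q(u)\varphi=-\frac12\iint uu_*\,a(z)(X-X_*)\cdot(\nabla\varphi-\nabla\varphi_*)
\]
by means of $\chi=\chi(|z|)$, with $\chi$ as in Section \ref{s:fisher}. For $|z|\le2$ we have $|\nabla\varphi-\nabla\varphi_*|^2\le C|z|^2\br v^{k-2}\br{v_*}^{k-2}$. So the part containing $\chi$ is at most
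\begin{equation}\label{near}
CD^{1/2}\m_{k-2}\le C(D\,\m_k)^{1/2}\m_{k-3}^{1/2}.
\end{equation}
Since $a\nabla\chi=0$, the other part equals
\[
\iint uu_*(1-\chi)\,a:\nabla^2\varphi+\iint uu_*(1-\chi)\,b\cdot(\nabla\varphi-\nabla\varphi_*).
\]
The second integrand is symmetric, and non-positive because $\varphi$ is convex. The second integral is thus at most twice the integral over $\Gamma=\{|v|\ge R_0,\ |v_*|\le|v|/8\}$, where $R_0=R_0(\Lambda)$ is large. On $\Gamma$ we have $|z|\ge7|v_*|$, whence $z\cdot(\nabla\varphi-\nabla\varphi_*)\ge\frac57k\br v^{k-2}|z|^2$. Using $\Pi(z)v=\Pi(z)v_*$, we find on $\Gamma$
\[
a:\nabla^2\varphi+2b\cdot(\nabla\varphi-\nabla\varphi_*)\le\frac{k\br v^{k-2}}{|z|}\Big(2-\frac{20}7\Big)+\frac{k^2\br v^{k-4}|v_*|^2}{|z|}.
\]
The contribution of $\Gamma$ is therefore at most $-c\m_{k-3}+C\m_{k-5}$. Outside $\Gamma$ we use $(1-\chi)a:\nabla^2\varphi\le C\br v^{k-2}$ and Chebyshev's inequality in $v_*$, and obtain $C\m_{k-4}$. The lower moments and \eqref{near} are absorbed by Young's inequality.
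\end{proof}

For a density $u$ we put $\psi=\br v^{-3/2}u^2$. H\"older's inequality gives
\begin{equation}\label{interp}
\|u\|_{16/3}^4\le\|\psi\|_6^{39/22}\,\m_6(u)^{5/11}.
\end{equation}

\begin{lemma}[Propagation of the $L^4$ norm]\label{l:L4}
For every $\Lambda$ there is $\eta>0$ with the following property. Let $u$ solve \eqref{general} on $[0,\bar t]$, with $u(t)\in\cP_\Lambda$ and $\m_9(u(t))\le\Lambda$. Assume that for some $L$ and all $t\le\bar t$,
\begin{equation}\label{small}
\|(u-L)_+\|_2\le\eta,\qquad-\int u^4\,\nabla\cdot\cB\le\eta\big(1+\|\psi\|_6^2\big).
\end{equation}
Then, for $t\le\bar t$ and with $C=C(\Lambda,L)$,
\[
\|u(t)\|_4\le\|u(0)\|_4+C,\qquad\int_0^t\|u\|^4_{L^{12}(\B_1)}\le C\big(\|u(0)\|_4^4+t\big).
\]
\end{lemma}

\begin{proof}
The quantity $y=\int u^4$ satisfies
\[
y'\le-3\int A[u]\nabla u^2\cdot\nabla u^2+24\pi\int u^5-3\int u^4\nabla\cdot\cB .
\]
By \eqref{lower} and Sobolev's inequality, the first term is at most $-c\|\psi\|_6^2+Cy$. Next,
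\[
\int u^5\le Ly+\|\br v^3(u-L)_+\|_{3/2}\|\psi\|_6^2\le Ly+\Lambda^{1/3}\eta^{2/3}\|\psi\|_6^2 .
\]
Finally $y\le1+\|u\|^4_{16/3}\le1+C\|\psi\|_6^{39/22}$ by \eqref{interp}. For small $\eta$, Young's inequality gives $y'+y+\frac c2\|\psi\|_6^2\le C(\Lambda,L)$. Both claims follow.
\end{proof}

We shall check the first condition in \eqref{small} through the inequality
\begin{equation}\label{trunc}
\|(u-L)_+\|_2\le\|u-h\|_2+L^{-1/2}\|h\|_3^{3/2},\qquad h\ge0 .
\end{equation}

\begin{lemma}[Bounds for the regularized equation]\label{l:hdelta}
Let $I(u_0)+\|u_0\|_*\le N$. Then the solution $h_\delta$ of \eqref{reg} is global and, uniformly in $\delta$,
\[
\sup_{t\ge0}\|h_\delta(t)\|_3\le C(N,\nu),\qquad[h_\delta]_{\bar t}+\int_0^{\bar t}\|\br v^{7/2}\nabla h_\delta\|_2^2\dd t\le C(N,\nu,\bar t).
\]
\end{lemma}

\begin{proof}
The energy is conserved and the entropy decreases. So $h_\delta(t)\in\cP_\Lambda$, and the total decrease of entropy is at most $C(N)$. Proposition \ref{p:fisher} and $\|h\|_3\le CI(h)$ give the first bound. Lemma \ref{l:mom} and Gronwall's lemma give $\m_{50}(h_\delta)\le C(1+t)$. By \eqref{trunc} with $u=h=h_\delta$, Lemma \ref{l:L4} applies and bounds $[h_\delta]_{\bar t}$. In particular $h_\delta$ is global.

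Finally, test \eqref{reg} with $\br v^{10}h_\delta$. The term with $a_\delta$ is non-positive because the weight is radial. By \eqref{lower} and \eqref{upper},
\[
\ddt\int\br v^{10}h_\delta^2+c\int\br v^7|\nabla h_\delta|^2\le C\int\br v^{10}(h_\delta^2+h_\delta^3),
\]
and the right side is bounded by \eqref{weighted}.
\end{proof}

The next lemma requires no control of $\cA$ and $\cB$ near $v=0$, where the ions sit.

\begin{lemma}[Comparison]\label{l:comp}
Let $h_\delta$ be as in Lemma \ref{l:hdelta}. Let $u$ be a strong solution of \eqref{general} with $[u]_{\bar t}\le K$. Assume that, for $|v|\ge\delta$, $\cB$ is bounded and $|\cA-\nu a|\le\mu\le1$. Then
\[
\sup_{t\le\bar t}\|\br v^2(u-h_\delta)\|_2^2\le C\Big(\|\br v^2(u(0)-u_0)\|_2^2+\delta^{1/2}+\mu^2+\int_0^{\bar t}\!\!\int_{|v|\ge\delta}\br v^7|\cB|^2u^2\Big),
\]
where $C$ depends only on $N$, $\nu$, $K$ and an upper bound for $\bar t$.
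\end{lemma}

\begin{proof}
Write $h=h_\delta$ and $\phi=u-h$. Then $\partial_t\phi=\nabla\cdot(\bar A\nabla\phi-B[u]\phi+S)$, where
\[
\bar A=A[u]+\cA,\qquad S=A[\phi]\nabla h-B[\phi]h+(\cA-\nu a_\delta)\nabla h-\cB u .
\]
Let $\vartheta=1-\chi(|v|/\delta)$, $m=\br v^2\vartheta$ and $W=m\phi$. The coefficients are bounded on the support of $m$. Hence $W\in L^2_tH^1$ and $\partial_tW\in L^2_tH^{-1}$, and we may test with $m^2\phi$:
\begin{multline*}
\frac12\ddt\|W\|_2^2+\int\bar A\nabla W\cdot\nabla W=\int\phi^2\bar A\nabla m\cdot\nabla m+\int W\phi\,B[u]\cdot\nabla m\\
+4\pi\int uW^2-\int mS\cdot(\nabla W+\phi\nabla m).
\end{multline*}
By \eqref{lower}, the dissipation is at least $cP^2$, where $P=\|\br v^{-3/2}\nabla W\|_2$.

Since $m$ is radial, $\cA\nabla m\cdot\nabla m\le\mu|\nabla m|^2$. Also $|\phi\nabla m|\le2|W|+C|\phi\nabla\vartheta|$. By \eqref{upper}, the first two terms on the right are at most $C(\|W\|_2^2+\|\phi\nabla\vartheta\|_2^2)$. By \eqref{weighted} and the Gagliardo--Nirenberg inequality, the third is at most
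\[
4\pi\|\br v^3u\|_2\|\br v^{-3/2}W\|_4^2\le\tfrac c2P^2+C\|W\|_2^2 .
\]
The fourth is at most $\|\br v^{3/2}mS\|_2(P+\|\phi\nabla m\|_2)$. The $L^4$ bounds give
\[
\|\br v^2\phi\|_2\le\|W\|_2+C\delta^{3/4}.
\]
Using \eqref{difference} and the bound on $\|\br v^{7/2}h\|_3$ from \eqref{weighted}, we get
\[
\|\br v^{3/2}mS\|_2\le C\big(\|W\|_2+\delta^{3/4}+\mu\big)\big(1+\|\br v^{7/2}\nabla h\|_2\big)+\|\br v^{7/2}\vartheta\cB u\|_2 .
\]
Lastly,
\[
\int_0^{\bar t}\|\phi\nabla\vartheta\|_2^2\le\|\nabla\vartheta\|_{12/5}^2\int_0^{\bar t}\|\phi\|^2_{L^{12}(\B_1)}\le C\delta^{1/2}.
\]
Gronwall's lemma and Lemma \ref{l:hdelta} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:LL}]
Apply Lemma \ref{l:comp} to $u=h_{\delta'}$ with $\delta'<\delta$, so that $\mu=0$ and $\cB=0$. It shows that $\br v^2h_\delta$ is Cauchy in $C([0,\bar t];L^2)$ as $\delta\to0$. The limit $u$ of $h_\delta$ inherits the bounds of Lemma \ref{l:hdelta}. It solves \eqref{LL}, because $\nabla h_\delta\rightharpoonup\nabla u$ in $L^2_{t,v}$, $a_\delta-a\to0$ in $L^2$, and $A[h_\delta]$ and $B[h_\delta]$ converge by \eqref{difference}. By Lemma \ref{l:comp} again, every strong solution with datum $u_0$ is the limit of $h_\delta$. This proves uniqueness.

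By \eqref{HMT} and conservation of energy, $H(h_\delta(0))-H(h_\delta(t))\le H(h_\delta(0)|M_{T[h_\delta(0)]})$, which tends to $H(u_0|M_{T[u_0]})$. By convexity, $I(h_\delta(0))\le I(u_0)+C\delta$. So \eqref{fisher-bound} follows from Proposition \ref{p:fisher} and the lower semicontinuity of $I$.
\end{proof}

\section{Moments and entropy, uniformly in the mass ratio}\label{s:relax}

\subsection{What the entropy dissipation controls}
The first two lemmas are versions of estimates from \cite{Des,CDH}. We prove them because we need to keep track of the affine part of $\nabla\log u$. Their constants depend only on $\Lambda$.

\begin{lemma}\label{l:korn}
Let $u\in\cP_\Lambda\cap\mathcal S$ be positive. There are $\beta\in\R$ and $p\in\R^3$ such that $E=\nabla\log u+\beta v-p$ satisfies
\begin{equation}\label{korn}
\int u\br v^{-3}|E|^2\le CD(u),\qquad\beta^2+|p|^2\le C(1+D(u)).
\end{equation}
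Moreover, there is $d_0=d_0(\Lambda)\in(0,1]$ such that $\beta\ge1/\Lambda$ whenever $D(u)\le d_0$.
\end{lemma}

\begin{proof}
Let $D=D(u)$ and $d(v,v_*)=|v-v_*|^{-3}|(v-v_*)\times(X-X_*)|^2$. Take $R$ and $r_1$ from Lemma \ref{l:lower}. Consider the triples $(v_1,v_2,v_3)\in\B_R^3$ such that $|v_2-v_1|\ge r_1$ and $v_3$ is at distance at least $r_1$ from the line through $v_1$ and $v_2$. They have $u^{\otimes3}$-measure greater than $\frac12$. By Markov's inequality, one of them satisfies
\[
\sum_i\int u(v)\,d(v,v_i)\dd v+\sum_{i<j}d(v_i,v_j)\le24D .
\]
Choose $\beta$ and $p$ so that $E(v_1)=0$ and $E(v_2)\cdot(v_2-v_1)=0$. Replacing $X$ by $E$ does not change $d$. The bound on $d(v_1,v_2)$ gives $|E(v_2)|^2\le CD$. The bounds on $d(v_1,v_3)$ and $d(v_2,v_3)$ then give $|E(v_3)|^2\le CD$, since the triangle is non-degenerate. For the same reason, for all $v,e\in\R^3$,
\[
|e|\le C\big(|(v_2-v_1)\times e|+|(v_3-v_1)\times e|\big)\le C\sum_i|(v-v_i)\times e| .
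\]
With $e=E(v)$ we obtain $|E(v)|^2\le C\br v^3\sum_id(v,v_i)+C\br v^2D$. This proves the first bound.

For a vector field $Z$, integration by parts gives
\begin{equation}\label{test}
\int u\,(\beta v-p)\cdot Z=\int u\,\nabla\cdot Z+\int uE\cdot Z .
\end{equation}
The choice $Z=\br v^{-3}(\beta v-p)$ and \eqref{spread} give the second bound. Now take $Z=\chi(|v|/R_1)(v-\bar v)$, with $\bar v$ such that $\int uZ=0$. The left side of \eqref{test} is $\beta$ times a number in $(0,\Lambda]$. For $R_1=R_1(\Lambda)$ large, the right side is at least $2-CD^{1/2}$. The last claim follows.
\end{proof}

For $\beta>0$, let $M_{\beta,p}$ be the Gaussian probability density with $\nabla\log M_{\beta,p}=p-\beta v$.

\begin{lemma}\label{l:EEP}
In Lemma \ref{l:korn}, if $D(u)\le d_0$, then $H(u|M_{\beta,p})\le C\,D(u)^{1/2}\,\m_{k_*}(u)^{1/100}$.
\end{lemma}

\begin{proof}
The pair $(\beta,p)$ lies in a compact subset of $(0,\infty)\times\R^3$. Let $M=M_{\beta,p}$. For $R_2$ large, $(R_2^2+|v|^2)^{-3/2}M$ is uniformly log-concave, and it is comparable to $\br v^{-3}M$. By the Bakry--\'Emery and Holley--Stroock criteria \cite{BGL}, the measure $\br v^{-3}M\dd v$ satisfies a logarithmic Sobolev inequality with a constant $C(\Lambda)$. We apply it to $u/M$ and use \eqref{korn}:
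\[
\int\br v^{-3}\Phi\le CD(u),\qquad\Phi=u\log\frac u{\lambda M}-u+\lambda M\ge0,\qquad\lambda=\frac{\int\br v^{-3}u}{\int\br v^{-3}M}\in[c,C].
\]
We have $\Phi\le u^{3/2}+C\br v^2u+CM$. By \eqref{korn} and Sobolev's inequality, $\|\br v^{-3}u\|_3\le C$. Hence
\[
\int\br v^{297}u^{3/2}\le\|\br v^{-3}u\|_3^{3/4}\m_{399}(u)^{3/4},\qquad\int\br v^{297}\Phi\le C\m_{k_*}(u).
\]
Since $\lambda-1-\log\lambda\ge0$, H\"older's inequality gives
\[
H(u|M)\le\int\Phi\le CD(u)^{99/100}\m_{k_*}(u)^{1/100},
\]
and $D(u)\le1$.
\end{proof}

From now on $(f,g)$ solves \eqref{system} with data in $\Omega_N$. At each time $t>0$, Lemma \ref{l:korn} provides $(\beta,p,E)$ for $f$ and $(\beta',p',E')$ for $g$.

\begin{lemma}\label{l:cross}
With $C=C(N)$,
\[
|p|^2\le C(D(f)+D_L),\qquad|p-\eps p'|^2+\eps^2|\beta-\beta'|^2\le C\cD,\qquad|p|^2\le C(\cD+\eps^2).
\]
\end{lemma}

\begin{proof}
Since $z\times v=\eps z\times w$,
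\begin{align*}
z\times\nabla\log f&=z\times(p-\eps\beta w+E),\\
z\times\xi&=z\times\big(p-\eps p'+\eps(\beta'-\beta)w+E-\eps E'\big).
\end{align*}
Square these identities and integrate against $fg$ over $\B_R\times\B_R$, where $|z|\le2R$. The left sides are bounded by $CD_L$ and $CD_\times$. The terms with $E$ and $\eps E'$ are bounded by $CD(f)$ and $C\eps^2D(g)$. To the remaining affine functions of $w$ we apply the first inequality of \eqref{spread} in $v$, and then the second in $w$. This gives the first two bounds. The third follows because $\eps^2|p'|^2\le C\eps^2(1+D(g))$.
\end{proof}

Since $B[f]=a*\nabla f$ and $a(y-v)v=a(y-v)y$, the electron drag has the decomposition
\begin{equation}\label{drag}
B[f](y)=-A[f](y)(\beta y-p)+\cR(y),\qquad\cR=a*(fE).
\end{equation}

\subsection{Conditional estimates}
Suppose that on an interval $[0,\bar t]$
\begin{equation}\label{boot}
\|f(t)\|_*\le K,\qquad\|g(t)\|_4\le K' .
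\end{equation}
The dependence of the constants is essential. We write $C,c$ for constants that depend only on $N$, and $C_K,c_K$ for those that depend only on $N$ and $K$. The phrase ``$\eps$ small'' allows a threshold depending on $N$, $K$ and $K'$. Nothing depends on $\bar t$.

By \eqref{korn}, \eqref{upper}, \eqref{holder} and Cauchy--Schwarz,
\begin{equation}\label{R}
|\cR(y)|\le C_KD(f)^{1/2}\br y^{-1},\qquad|\cR(y)-\cR(0)|\le C_KD(f)^{1/2}|y|^{1/80}.
\end{equation}

\begin{lemma}[Slow growth of polynomial moments]\label{l:growth}
Under \eqref{boot}, for $\eps$ small and $t\le\bar t$,
\[
\m_{k_*}(g)\le C_K(1+\eps t),\qquad\m_{k_*}(f)\le C(1+t)^2 .
\]
\end{lemma}

\begin{proof}
Let $k=k_*$ and $\varphi=\br\cdot^k$.

\subsubsection*{Step 1. (Ions)}
Let $S_g$ be the last integral in \eqref{weak-g}. We claim that
\begin{equation}\label{Sg}
S_g\le C_K\eps^2+C_K\cD\,\m_k(g).
\end{equation}
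If $D(f)>d_0$, this is immediate from \eqref{upper}. Otherwise $\beta\ge c$. Put $y=\eps w$ and $A=A[f](y)$, so that $c\br y^{-3}\le A\le C_K\br y^{-1}$. By \eqref{drag}, \eqref{R} and Young's inequality,
\begin{align*}
\eps B[f](y)\cdot w&=-\eps^2\beta Aw\cdot w+\eps Ap\cdot w+\eps\cR(y)\cdot w\\
&\le-c\,\eps^2|w|^2\br y^{-3}+C_K|p|^2\br y^{-1}+C_KD(f)\br y .
\end{align*}
Now use $|p|^2\le C(\cD+\eps^2)$. The integrand of $S_g$ is at most
\[
g\br w^{k-2}\Big(\eps^2\br y^{-3}\big(C_K\br y^2-c|w|^2\big)+C_K\cD\br w\Big).
\]
For $\eps$ small, $C_K\br y^2-c|w|^2\le C_K-\frac c2|w|^2$, and \eqref{Sg} follows. With Lemma \ref{l:mom},
\[
\ddt\m_k(g)\le C_K\eps+C_K\cD\,\m_k(g).
\]
Since $\int\cD\dd t\le C$, Gronwall's lemma gives the first bound.

\subsubsection*{Step 2. (Electrons)}
We have $z\cdot v=|z|^2+\eps z\cdot w$ and $|\Pi(z)v|^2\le\eps|w||v|$. Hence the terms of order $\eps^0$ in \eqref{weak-f} cancel:
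\begin{align*}
a:\nabla^2\varphi+(1+\eps^2)b\cdot\nabla\varphi
&=-2k\br v^{k-2}\Big(\frac{\eps^2}{|z|}+\eps(1+\eps^2)\frac{z\cdot w}{|z|^3}\Big)+k(k-2)\br v^{k-4}\frac{|\Pi(z)v|^2}{|z|}\\
&\le C\eps|w|\br v^{k-2}\big(|z|^{-2}+\br v^{-1}|z|^{-1}\big).
\end{align*}
If $|z|\ge\br v/2$, this is at most $C|w|\br v^{k-4}$. Otherwise $\br v\le2\br w$, and it is at most $C\eps\br w^{k-1}|z|^{-2}$. By \eqref{upper}, the cross term in \eqref{weak-f} is at most $C\m_{k-4}(f)+C_K\eps\,\m_k(g)$. For $\eps$ small, Step 1 bounds the last quantity by $1+t$. Lemma \ref{l:mom} gives
\[
\ddt\m_k(f)\le C(1+t)+CD(f)\m_k(f),
\]
and the second bound follows.
\end{proof}

\begin{proposition}[Conditional relaxation]\label{p:relax}
Under \eqref{boot}, for $\eps$ small and $t\le\bar t$,
\begin{gather}
\cH(t)\le C_K\eps^{-2}t^{-24/25}\quad\text{if }t\ge1,\label{rel-H}\\
H(f|M_{T_e})\le C\big((1+t)^{-1/2}+\eps^{2/5}\big),\label{rel-f}\\
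H(g|M_{T_i})\le C_K\big((1+\eps t)^{-1/2}+\eps^{1/15}\big),\label{rel-g}\\
\m_{50}(f)\le C,\qquad\m_{50}(g)\le C_K.\label{rel-m}
\end{gather}
\end{proposition}

\begin{proof}
We use the following comparison three times. For constants $\lambda>0$ and $\mu\ge0$,
\begin{equation}\label{ode}
y'\le-\lambda y^2+\mu\ \text{ on }[0,t]\quad\Longrightarrow\quad y(t)\le(\lambda t)^{-1}+(\mu/\lambda)^{1/2}.
\end{equation}
The three relative entropies in the statement are bounded by $C$. Also, for $u\in\cP_\Lambda$, $H(u|M_{\beta,p})$ is uniformly Lipschitz in $(\beta,p)$ on compact subsets of $(0,\infty)\times\R^3$.

\subsubsection*{Step 1. (The whole mixture)}
Suppose $\cD\le\eps d_0$. Then Lemma \ref{l:EEP} applies to both $f$ and $g$. The pair $(M_{\beta',\eps p'},M_{\beta',p'})$ is of the form \eqref{equilibrium}. By Lemmas \ref{l:cross} and \ref{l:growth},
\begin{align*}
\cH&\le H(f|M_{\beta,p})+H(g|M_{\beta',p'})+C\big(|\beta-\beta'|+|p-\eps p'|\big)\\
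&\le C_K\eps^{-1}(1+t)^{1/50}\cD^{1/2}.
\end{align*}
The resulting bound is trivial if $\cD>\eps d_0$. Thus $\cH'\le-c_K\eps^2(1+t)^{-1/25}\cH^2$, and \eqref{ode} gives \eqref{rel-H}. In particular, for $\eps$ small,
\begin{equation}\label{late}
\cH(t)\le t^{-1/4}\le\eps\qquad\text{if }t\ge\eps^{-4}.
\end{equation}
The means of $f_\infty$ and $g_\infty$ are $O(\eps)$. So \eqref{late} and \eqref{HMT} prove \eqref{rel-f} and \eqref{rel-g} for $t\ge\eps^{-4}$.

\subsubsection*{Step 2. (Exchange terms)}
In \eqref{Ti}, write $B[f](\eps w)=B[f](0)+O(C_K|\eps w|^{1/4})$ by \eqref{holder}, and use $|\int wg|\le C\eps$. This gives $|T_e'|=|T_i'|\le C_K\eps^{5/4}$. Moreover,
\[
\eps^2\int f(\eps w)g(w)\dd w\le\eps^{5/4}\|f\|_4\|g\|_{4/3}.
\]
Put $y_e=H(f|M_{T_e})$ and $y_i=H(g|M_{T_i})$. For $\eps$ small, \eqref{entropies} and \eqref{HMT} yield
\[
y_e'\le-D(f)-D_L+\eps,\qquad y_i'\le-\eps D(g)+\eps^{6/5}.
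\]

\subsubsection*{Step 3. (Each species, for $t\le\eps^{-4}$)}
If $D(f)\le d_0$, then $y_e\le H(f|M_{\beta,0})\le H(f|M_{\beta,p})+C|p|$. By Lemmas \ref{l:EEP}, \ref{l:cross} and \ref{l:growth},
\[
y_e^2\le C(1+t)^{1/25}(D(f)+D_L),
\]
and this is trivial if $D(f)>d_0$. By \eqref{ode}, $y_e\le C(t^{-24/25}+\eps^{1/2}t^{1/50})$ for $t\ge1$. This proves \eqref{rel-f}.

For the ions, let $s=\eps t$. The Gaussian $M_{\beta,p}$ that minimizes $H(g|M_{\beta,p})$ has the mean and the energy of $g$, and this mean is $O(\eps)$. So $y_i\le H(g|M_{\beta',p'})+C\eps^2$ when $D(g)\le d_0$. As before,
\[
y_i^2\le C_K(1+s)^{1/50}(D(g)+\eps^4),\qquad\frac{\mathrm dy_i}{\mathrm ds}\le-c_K(1+s)^{-1/50}y_i^2+2\eps^{1/5}.
\]
Hence $y_i\le C_K(s^{-49/50}+\eps^{1/10}s^{1/100})$ for $s\ge1$. Since $s\le\eps^{-3}$, this proves \eqref{rel-g}.

\subsubsection*{Step 4. (Uniform moments)}
Let $(M^e,M^i)$ be $(M_{T_e},M_{T_i})$ for $t\le\eps^{-4}$ and $(f_\infty,g_\infty)$ afterwards. By \eqref{rel-f}, \eqref{rel-g} and \eqref{late},
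\[
\|f-M^e\|_1\le C(1+t)^{-1/20},\qquad\|g-M^i\|_1\le C_K(1+\eps t)^{-1/90}.
\]
Since $k_*=100\cdot50$, we have $\m_{50}(|\phi|)\le\|\phi\|_1^{99/100}\m_{k_*}(|\phi|)^{1/100}$. Apply this to the two differences and use Lemma \ref{l:growth}. Because $\frac{99}{2000}>\frac2{100}$ and $\frac{99}{9000}>\frac1{100}$, we obtain \eqref{rel-m}.
\end{proof}

\section{Proof of Existence and Uniqueness Theorem \ref{t:exist}}\label{s:exist}

Assume \eqref{boot} on $[0,\bar t]$, and keep the conventions on constants. We shall show that for $\eps$ small
\begin{equation}\label{improve}
\|f(t)\|_*\le C,\qquad\|g(t)\|_4\le C_K\qquad\text{on }[0,\bar t].
\end{equation}

\subsubsection*{Step 1. (The two equations in the form \eqref{general})}
The electrons solve \eqref{general} in the time $t$, with
\[
\cA=A[g_\eps],\qquad\cB=B[g](v/\eps),\qquad-\nabla\cdot\cB=8\pi\eps^2g_\eps .
\]
The ions solve it in the time $s=\eps t$, with
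\[
\cA=\eps A[f](\eps w),\qquad\cB=B[f](\eps w),\qquad-\nabla\cdot\cB=8\pi\eps f(\eps w).
\]
By \eqref{basic} and \eqref{rel-m}, Lemma \ref{l:L4} provides $\eta_e=\eta_e(N)$ for $f$ and $\eta_i=\eta_i(N,K)$ for $g$. We have
\begin{gather*}
\eps^2\int f^4g_\eps\le\eps\|\br w^3g\|_{3/2}\|\br v^{-3/2}f^2\|_6^2,\\
\eps\int g^4f(\eps w)\dd w\le\eps^{1/4}\|f\|_4\|g\|_{16/3}^4 .
\end{gather*}
In view of \eqref{weighted} and \eqref{interp}, the second condition in \eqref{small} holds for both species when $\eps$ is small. The first holds for some $L=L(N,K,K')$, since $\|(u-L)_+\|_2\le\|u\|_4^2/L$. By Lemma \ref{l:L4}, the quantities $[f]$ and $[g]$ are therefore bounded independently of $\eps$, on bounded intervals of their respective times.

\subsubsection*{Step 2. (Initial layers)}
Let $h^e_\delta$ solve \eqref{reg} with $\nu=1$ and $u_0=f_0$. Let $h^i_\delta$ solve it with $\nu=0$ and $u_0=g_0$. In this step $C'$ depends on $N$, $K$, $K'$ and $\delta$.

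For $|v|\ge\delta$, split $A[g_\eps](v)-a(v)=\int g(w)(a(v-\eps w)-a(v))\dd w$ at $\eps|w|=\delta/2$. By \eqref{upper} applied to $g$,
\[
|A[g_\eps](v)-a(v)|\le\frac{C\eps}{\delta^2}+\frac{C\eps^2}{\delta^2}\int g|w|^2\Big(\frac1{\eps|v/\eps-w|}+\frac1\delta\Big)\dd w\le C'\eps,
\]
and $|B[g](v/\eps)|\le C'\eps^2$. For the ions, $|\cA|\le C_K\eps$. The field $B[M_{T_e}]$ is Lipschitz and vanishes at $0$. So \eqref{difference} and \eqref{rel-f} give
\[
|B[f](\eps w)|\le C\eps|w|+C_K\big((1+s/\eps)^{-1/2}+\eps^{2/5}\big)^{1/18},
\]
while $\|\br w^{9/2}g\|_2\le C'$. Lemma \ref{l:comp} now shows that, for every $t_0$,
\begin{equation}\label{layers}
\sup_{t\le t_0}\|\br v^2(f(t)-h_\delta^e(t))\|_2+\sup_{\eps t\le t_0}\|\br w^2(g(t)-h^i_\delta(\eps t))\|_2\le C''\delta^{1/4}+o(1).
\end{equation}
Here $t\le\bar t$ and $C''=C''(N,K,K',t_0)$. The term $o(1)$ tends to $0$ with $\eps$, at a rate depending only on $N,K,K',t_0,\delta$.

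\subsubsection*{Step 3. (Improved bounds)}
We have $\|\phi\|_2\le\|\phi\|_1^{1/3}\|\phi\|_4^{2/3}$. By \eqref{rel-f} and \eqref{rel-g}, there is thus $t_0=t_0(N,K,K')$ such that, for $\eps$ small,
\[
\|f-M_{T_e}\|_2\le\frac{\eta_e}2\ \text{ if }t\ge t_0,\qquad\|g-M_{T_i}\|_2\le\frac{\eta_i}2\ \text{ if }\eps t\ge t_0 .
\]
Choose $\delta$, and then $\eps$, so that the right side of \eqref{layers} is at most $\frac12\min\{\eta_e,\eta_i\}$.

By Lemma \ref{l:hdelta}, the functions $h^e_\delta$, $h^i_\delta$, $M_{T_e}$ and $M_{T_i}$ are bounded in $L^3$ by a constant that depends only on $N$, and not on $t_0$ or $\delta$. By \eqref{trunc}, the first condition in \eqref{small} now holds on all of $[0,\bar t]$, with $L=L(N)$ for $f$ and $L=L(N,K)$ for $g$. Lemma \ref{l:L4} and \eqref{rel-m} give \eqref{improve}.

\subsubsection*{Step 4. (Conclusion)}
We may assume that the constants in \eqref{improve} exceed $N$. Choose $K=2C$, then $K'=2C_K$, and finally $\eps_0(N)$ so that all the smallness conditions hold. The norms in \eqref{boot} are continuous in time and start at or below half of their bounds. By \eqref{improve} they never reach these bounds. Hence \eqref{boot} holds on the whole lifespan, which is infinite by Proposition \ref{p:local}. That proposition also gives uniqueness. The uniform estimate follows from \eqref{boot} and \eqref{rel-m}.\qed

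\section{Proof of Theorem \ref{t:epoch} (Epochal relaxation)}\label{s:epoch}

Now $K$ and $K'$ are fixed, and all constants depend only on $N$. Parts (a) and (d) are contained in Proposition \ref{p:relax}.

\subsubsection*{Step 1. (The energy exchange)}
Let $\tau=\eps^2t$. We claim that
\begin{equation}\label{law}
\Big|\frac{\mathrm dT_i}{\mathrm d\tau}-c_*\frac{T_e-T_i}{T_e^{3/2}}\Big|\le C\mathfrak e,\qquad\mathfrak e=\eps+\|f-M_{T_e}\|_1^{1/9}+\eps^{-79/80}\cD^{1/2}.
\end{equation}
If $D(f)>d_0$, this follows from the bound $|\mathrm dT_i/\mathrm d\tau|\le C\eps^{-3/4}$ obtained in the proof of Proposition \ref{p:relax}. Let $D(f)\le d_0$. By \eqref{Ti} and \eqref{drag}, with $A=A[f](\eps w)$,
\[
\frac32\frac{\mathrm dT_i}{\mathrm d\tau}=\int g\big(\operatorname{tr}A-\beta Aw\cdot w\big)+\frac1\eps\int g\,w\cdot\big(Ap+\cR(\eps w)\big)+O(\eps).
\]
In the second integral, add and subtract the value of $Ap+\cR(\eps w)$ at $w=0$. By \eqref{basic}, \eqref{upper}, \eqref{R} and Lemma \ref{l:cross}, this term is
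\[
O\big(|p|+\eps^{-79/80}D(f)^{1/2}\big)=O(\mathfrak e).
\]
For the first integral, note that $A[M_T](0)=\frac23\big(\int M_T|v|^{-1}\big)\Id=\frac12c_*T^{-1/2}\Id$. By \eqref{upper} and \eqref{difference},
\[
A=\tfrac12c_*T_e^{-1/2}\Id+O(\mathfrak e\br w).
\]
The choice $Z=v$ in \eqref{test} gives $3\beta T_e=3+p\cdot\int vf+\int fE\cdot v$, so that $\beta=T_e^{-1}+O(\mathfrak e)$. The first integral is therefore $\frac32c_*T_e^{-1/2}(1-T_i/T_e)+O(\mathfrak e)$. This proves \eqref{law}.

\subsubsection*{Step 2. (Comparison with the Landau--Spitzer equations)}
By \eqref{basic}, $\int_0^\infty\cD\dd\tau\le C\eps^2$. Together with part (a), this gives
\begin{equation}\label{avg}
\sup_{\tau_0\ge0}\int_{\tau_0}^{\tau_0+1}\mathfrak e\dd\tau\le C\big(\eps+\eps^{1/18}+\eps^{1/45}+\eps^{1/80}\big)\le C\eps^{1/80}.
\end{equation}
Both $T_e+T_i$ and $\Theta_e+\Theta_i$ equal the same constant $2\bar T$. The difference $x=\Theta_e-\Theta_i$ solves $x'=-G(x)$, where $G(x)=2c_*x(\bar T+x/2)^{-3/2}$. By \eqref{law}, $T_e-T_i$ solves the same equation up to $O(\mathfrak e)$. For $|x|<2\bar T$,
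\[
G'(x)=2c_*(\bar T-x/4)(\bar T+x/2)^{-5/2}\ge c .
\]
Hence the two differences are within $C\int_0^\tau e^{-c(\tau-\tau')}\mathfrak e\dd\tau'$ of each other. By \eqref{avg}, part (b) follows.

\subsubsection*{Step 3. (Matching the epochs)}
Fix $t_0$. In \eqref{layers}, let $\eps\to0$ and then $\delta\to0$. Since $\|\phi\|_1\le C\|\br v^2\phi\|_2$, we get $f\to f^0$ in $L^1$, uniformly on $[0,t_0]$. On this interval also $\Theta_e(\eps^2t)\to\Theta_e(0)$ uniformly. For $t\ge t_0$, parts (a) and (b) give
\[
\|f(t)-M_{\Theta_e(\eps^2t)}\|_1\le C\big(t_0^{-1/4}+\eps^{1/80}\big).
\]
Letting $\eps\to0$ at fixed $t$, we deduce $\|f^0(t)-M_{\Theta_e(0)}\|_1\le Ct_0^{-1/4}$ for $t\ge t_0$. So the upper limit of the first supremum in (c) is at most $Ct_0^{-1/4}$, and $t_0$ is arbitrary. The same argument in the time $s=\eps t$ applies to the ions.\qed

\appendix

\section{Local Existence and Uniqueness Theory}

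The following statement is standard; see \cite{GS,JWY} for related ones. It covers \eqref{reg}, and \eqref{system} in the unknowns $(f,g_\eps)$. Its constants are used only qualitatively.

\begin{proposition}\label{p:local}
Let $\alpha_{ij},\beta_{ij}>0$, and let $A_0(v)\ge0$ be a symmetric matrix, bounded together with all its derivatives. Consider the finite system
\[
\partial_tu_i=\nabla\cdot(\mathsf A_i\nabla u_i-\mathsf B_iu_i),\qquad\mathsf A_i=A_0+\sum_j\alpha_{ij}A[u_j],\qquad\mathsf B_i=\sum_j\beta_{ij}B[u_j].
\]
Let the data be smooth probability densities whose derivatives of every order $n\ge0$ are $O(\br v^{-\ell})$, with $\ell\ge100$. Then there is a unique maximal non-negative classical solution, on an interval $[0,t^*)$, such that locally uniformly in time
\[
u_i\le C\br v^{-\ell},\qquad|\nabla^nu_i|\le C\br v^{3n+8-\ell}\quad\text{for }3n+8\le\ell .
\]
It is positive for $t>0$, and a lower bound $c\br v^{-\ell}$ on the data persists locally in time. If $t^*<\infty$, then $\sum_i\|u_i\|_4$ is unbounded on $[0,t^*)$. In particular, Schwartz data give Schwartz solutions.
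\end{proposition}

\begin{proof}
\emph{Existence.} Let the data be bounded by $K\br v^{-6}$. Compute the coefficients from continuous curves of probability densities $\tilde u_j\le2K\br v^{-6}$. In non-divergence form, the resulting linear equations have bounded coefficients. Their principal part is Lipschitz in $v$, and locally uniformly elliptic by \eqref{lower}. They have unique bounded solutions, which are probability densities and obey local H\"older estimates \cite{LSU}. For every $k$, the function $e^{Ct}\br v^{-k}$ is a supersolution and $e^{-Ct}\br v^{-k}$ is a subsolution when $C=C(k,K)$ is large. For a short time, the map $\tilde u\mapsto u$ is therefore a continuous compact map of a closed convex set into itself, and Schauder's theorem gives a fixed point. The same barriers give the bounds on $u_i$, and positivity follows from the strong maximum principle.

\emph{Derivatives.} Let $m_n=\br v^{\ell-2-3n}$. As long as this exponent is non-negative, we show by induction that
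\[
m_n\nabla^nu\in L^\infty_tL^2,\qquad\br v^{-3/2}m_n\nabla^{n+1}u\in L^2_{t,v}.
\]
For $n=0$ this is the energy estimate. A derivative $\phi$ of $u_i$ of order $n\ge1$ solves $\partial_t\phi=\nabla\cdot(\mathsf A_i\nabla\phi+F)$. Each term of $F$ is of one of two types. The first is a bounded function times a derivative of $u$ of order at most $n$. The second is a Calder\'on--Zygmund transform of $\nabla^{n_1}u$ times $\nabla^{n_2}u$, with $n_1+n_2=n-1$. The induction hypothesis and $H^1\subset L^4$ give $\br v^{3/2}m_nF\in L^2_{t,v}$. The energy estimate with weight $m_n$, justified by difference quotients, closes the induction. The pointwise bounds follow from $H^2\subset L^\infty$.

\emph{Uniqueness.} The difference $\phi$ of two solutions solves the linear equation associated with the first. The source is bounded in $L^2(\br v^4\dd v)$ by $C\|\br v^2\phi\|_2$, by \eqref{difference}. Since $\mathsf A_i$, $\mathsf B_i$ and $\nabla\cdot\mathsf B_i$ are bounded, $\ddt\|\br v^2\phi\|_2^2\le C\|\br v^2\phi\|_2^2$.

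\emph{Continuation.} Suppose that $t^*<\infty$ and the $L^4$ norms are bounded. Then $\mathsf A_i$, $\nabla\mathsf A_i$ and $\mathsf B_i$ are bounded. Hence $\ddt\m_{18}(u_i)\le C\m_{18}(u_i)$, and $\|\br v^6u_i\|_2$ is bounded by interpolation. On $y+\B_2$ the ellipticity constant is at least $\lambda=c\br y^{-3}$. Moser's iteration gives
\[
\sup_{[0,t^*)\times(y+\B_1)}u_i\le C\lambda^{-2}\Big(\|u_i\|_{L^2([0,t^*)\times(y+\B_2))}+\sup_{y+\B_2}u_i(0)\Big)\le C .
\]
So $\nabla\cdot\mathsf B_i$ is bounded. The barriers and the derivative estimates then hold up to $t^*$, and the solution can be continued.
\end{proof}

\section{Upper and lower bounds for the coefficients}

\begin{lemma}[Lower bounds]\label{l:lower}
There are $R,r_1,c>0$, depending only on $\Lambda$, with the following properties. Every $u\in\cP_\Lambda$ has mass at least $\frac9{10}$ in $\B_R$, and mass at most $\frac1{10}$ in the part of $\B_R$ within distance $r_1$ of any given line. For all $y,e,p\in\R^3$ and $\beta\in\R$,
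\begin{gather}
\int_{\B_R}u\,|(v-y)\times e|^2\ge c|e|^2,\qquad\int_{\B_R}u\,|\beta v-p|^2\ge c(\beta^2+|p|^2),\label{spread}\\
A[u](y)\ge c\br y^{-3}\Id .\label{lower}
\end{gather}
\end{lemma}

\begin{proof}
The statements on the mass follow from Chebyshev's inequality and the uniform integrability of $\cP_\Lambda$. For $|e|=1$, $|(v-y)\times e|$ is the distance from $v$ to a line. This gives the first inequality in \eqref{spread}. In the same way the second integral is at least $c\beta^2$, and $|p|\le|\beta v-p|+R|\beta|$ on $\B_R$. Finally, \eqref{lower} follows from $a(z)e\cdot e=|z|^{-3}|z\times e|^2$.
\end{proof}

\begin{lemma}[Upper bounds]
Let $u$ be a probability density with $\|u\|_*\le K$. Then, with $C=C(K)$,
\begin{gather}
\|\br v^5u\|_q\le C\qquad\text{for }1\le q\le\tfrac{40}{13},\label{weighted}\\
\int\frac{u\br v^3}{|y-v|^2}\dd v+|A[u](y)|^2+|\nabla A[u](y)|+|B[u](y)|\le C\br y^{-2},\label{upper}\\
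|B[u](y)-B[u](0)|\le C|y|^{1/4},\qquad\int u\br v^3|a(y-v)-a(v)|^2\dd v\le C|y|^{1/40}.\label{holder}
\end{gather}
For a function $\phi$ of any sign,
\begin{equation}\label{difference}
\begin{aligned}
\|A[\phi]\|_\infty+\|B[\phi]\|_6&\le C\|\br v^2\phi\|_2,\\
\|A[\phi]\|_\infty+\|B[\phi]\|_\infty&\le C\|\phi\|_1^{1/9}\big(\|\phi\|_1+\|\phi\|_4\big)^{8/9},
\end{aligned}
\end{equation}
with an absolute constant $C$.
\end{lemma}

\begin{proof}
H\"older's inequality gives $\|\br v^5u\|_{40/13}\le\|u\|_4^{9/10}\m_{50}(u)^{1/10}$, and \eqref{weighted} follows. Since $\br y^2\le2\br v^2\br{y-v}^2$, the integral in \eqref{upper} is at most
\[
2\br y^{-2}\int u\br v^5\big(1+|y-v|^{-2}\big)\dd v .
\]
The last integral is bounded because $\frac{40}{13}>3$. The other terms in \eqref{upper} are bounded by a multiple of the first.

By scaling, $\|b(\cdot-y)-b\|_{4/3}=C|y|^{1/4}$ and $\|a(\cdot-y)-a\|_{80/27}=C|y|^{1/80}$, both norms being finite. H\"older's inequality gives \eqref{holder}.

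The first line of \eqref{difference} follows from Cauchy--Schwarz and the Hardy--Littlewood--Sobolev inequality. For the second, use $|z|^{-1}\le1+|z|^{-2}$ and optimize over $r$ in
\[
|\cdot|^{-2}*|\phi|\le r^{-2}\|\phi\|_1+Cr^{1/4}\|\phi\|_4 .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem{BGNS} C. Bardos, F. Golse, T. T. Nguyen and R. Sentis, The Maxwell--Boltzmann approximation for ion kinetic modeling, \emph{Phys. D}, \textbf{376--377} (2018), 94--107.

\bibitem{Caja} F.-U. Caja-Lopez, Uniqueness of bounded solutions to the fuzzy Landau and multiespecies Landau equations, preprint, arXiv:2603.27509.

\bibitem{CDH} K. Carrapatoso, L. Desvillettes and L. He, Estimates for the large time behavior of the Landau equation in the Coulomb case, \emph{Arch. Ration. Mech. Anal.}, \textbf{224} (2017), 381--420.

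\bibitem{DL} P. Degond and B. Lucquin-Desreux, The asymptotics of collision operators for two species of particles of disparate masses, \emph{Math. Models Methods Appl. Sci.}, \textbf{6} (1996), 405--436.

\bibitem{Des} L. Desvillettes, Entropy dissipation estimates for the Landau equation in the Coulomb case and applications, \emph{J. Funct. Anal.}, \textbf{269} (2015), 1359--1403.

\bibitem{DH} M. H. Duong and Z. He, Multi-species kinetic models: GENERIC formulation and Fisher information, preprint, arXiv:2602.09875.

\bibitem{FG} P. Flynn and Y. Guo, The massless electron limit of the Vlasov--Poisson--Landau system, arXiv:2301.00919.

\bibitem{GJL} I. M. Gamba, S. Jin and L. Liu, Asymptotic-preserving schemes for two-species binary collisional kinetic system with disparate masses I: time discretization and asymptotic analysis, arXiv:1810.11445.

\bibitem{GPC} I. M. Gamba and M. Pavi\'c-\v Coli\'c, On existence and uniqueness to homogeneous Boltzmann flows of monatomic gas mixtures, \emph{Arch. Ration. Mech. Anal.}, \textbf{235} (2020), 723--781; arXiv:1806.09331.

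\bibitem{GGL} W. Golding, M. Gualdani and A. Loher, Global smooth solutions to the Landau--Coulomb equation in $L^{3/2}$, \emph{Arch. Ration. Mech. Anal.} (2025).

\bibitem{Grad} H. Grad, Theory of rarefied gases, in \emph{Rarefied Gas Dynamics} (F. M. Devienne, ed.), Pergamon, 1960, 100--138.

\bibitem{GS} N. Guillen and L. Silvestre, The Landau equation does not blow up, \emph{Acta Math.}, \textbf{234} (2025), 315--375; arXiv:2311.09420.

\bibitem{ISV} C. Imbert, L. Silvestre and C. Villani, On the monotonicity of the Fisher information for the Boltzmann equation, arXiv:2409.01183.

\bibitem{JWY} J. Junn\'e, R. Winter and H. Yolda\c s, On the existence of solutions to the multi-species Landau equation, preprint, arXiv:2512.17082.

\bibitem{LSU} O. A. Lady\v zenskaja, V. A. Solonnikov and N. N. Ural'ceva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

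\bibitem{Landau} L. D. Landau, Die kinetische Gleichung f\"ur den Fall Coulombscher Wechselwirkung, \emph{Phys. Z. Sowjetunion}, \textbf{10} (1936), 154--164.

\bibitem{Spitzer} L. Spitzer, \emph{Physics of Fully Ionized Gases}, 2nd ed., Interscience, 1962.

\bibitem{TV} G. Toscani and C. Villani, On the trend to equilibrium for some dissipative systems with slowly increasing a priori bounds, \emph{J. Statist. Phys.}, \textbf{98} (2000), 1279--1309.

\bibitem{Zhu} Y. Zhu, Fisher information for the multi-species Landau system, preprint, arXiv:2512.17905.

\end{thebibliography}
\end{document}
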